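# Finiteness of saturated de Rham–Witt cohomology and its comparison with rigid cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a proper scheme over a perfect field $k$ of characteristic $p>0$, with arbitrary singularities. We prove that the cohomology of the saturated de Rham–Witt complex of Bhatt–Lurie–Mathew is finitely generated over $W(k)$, and that it becomes rigid cohomology after inverting $p$. This answers a question of Illusie. The main step is cohomological $h$-descent for rational Witt differentials, which Ertl and Miller proved for smooth schemes assuming resolution of singularities. We prove it unconditionally for all separated schemes of finite type. We also extend the slope $<1$ theorem of Berthelot–Bloch–Esnault to all slopes.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$. Put $W=W(k)$ and $K=W[1/p]$, and let $\mathrm{Sch}$ be the category of separated $k$-schemes of finite type.

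Bhatt, Lurie and Mathew [BLM] attach to a $k$-scheme $X$ its *saturated de Rham–Witt complex* $\mathcal W\Omega^\bullet_X=\varprojlim_r\mathcal W_r\Omega^\bullet_X$. It receives a map from the classical complex $W\Omega^\bullet_X$ of [Il1], and this map is an isomorphism for smooth $X$. For singular $X$ there are two basic questions.

1. Are the sheaves $\mathcal W_r\Omega^i_X$ coherent, so that the cohomology of a proper $X$ is finitely generated?
2. For proper $X$, is $R\Gamma(X,\mathcal W\Omega^\bullet_X)[1/p]$ isomorphic to $R\Gamma_{\rm rig}(X/K)$?

See Illusie's report [Il2] for background. The second question is Illusie's, and it is restated as open in [Fe, §5].

### Previous results

- For smooth $X$, both answers are positive by [Il1], [Be2] and [BLM]. The overconvergent comparison with rigid cohomology is due to Davis–Langer–Zink [DLZ] for smooth quasi-projective schemes, and to Lawless [La] without quasi-projectivity.
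- The sheaf $\mathcal W_1\Omega^0_X$ is the structure sheaf of the seminormalization [BLM], so it is coherent. Ogus [Og] proved coherence in all degrees for ideally toroidal singularities. For general $X$, Fernando [Fe] proved that $\mathcal W\Omega^i_X=0$ for $i>\dim X$.
- Berthelot, Bloch and Esnault [BBE] identified the slope $<1$ part of compactly supported rigid cohomology with Witt vector cohomology. Higher slopes have been described using auxiliary smooth schemes, either a hypercovering [Na] or an ambient scheme [Be3].
- Rational Witt vector cohomology satisfies $h$-descent [BS]. For $i>0$, Ertl and Miller [EM] compared the Zariski and $h$-cohomology of $W\Omega^i\otimes\mathbf Q$ on smooth schemes. Their result is unconditional for $H^0$ and assumes strong resolution of singularities for higher cohomology.

### New results

None of the following statements restricts the singularities, the dimension or $p$, and none assumes resolution of singularities.

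**Theorem A (finiteness).** *For $X\in\mathrm{Sch}$, each $\mathcal W_r\Omega^i_X$ is a coherent $W_r\mathcal O_X$-module. If $X$ is proper, then $R\Gamma(X,\mathcal W\Omega^\bullet_X)$ is a perfect complex of $W$-modules.*

**Theorem B (comparison).** *For $X\in \mathrm{Sch}$ there is a natural isomorphism from convergent cohomology,*
$$R\Gamma_{\rm conv}(X/K)\xrightarrow{\ \sim\ }R\Gamma(X,\mathcal W\Omega^\bullet_X)[1/p],$$
*compatible with products and Frobenius. If $X$ is proper, the source is $R\Gamma_{\rm rig}(X/K)$, and its part with slopes in $[i,i+1)$ is given by*
$$H^{n}_{\rm rig}(X/K)^{[i,i+1)}\cong H^{n-i}(X,\mathcal W\Omega^i_X)[1/p].$$

**Theorem C (isogeny).** *For a finitely generated $k$-algebra $A$ and $i\geq0$, the kernel and cokernel of $W\Omega^i_A\to\mathcal W\Omega^i_A$ are killed by a power of $p$.*

**Theorem D (descent).** *For each $i$, the functor $X\mapsto R\Gamma(X,W\Omega^i_X)[1/p]$ on $\mathrm{Sch}$ satisfies descent for $h$-hypercoverings. For all $X\in\mathrm{Sch}$ and all $j$,*
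$$H^j_{\rm Zar}(X,W\Omega^i\otimes\mathbf Q)\xrightarrow{\ \sim\ }H^j_h\bigl(X,(W\Omega^i\otimes\mathbf Q)_h\bigr).$$

By Theorem C, Theorem B also holds for the classical complex. Corollary 8.3 gives the version with compact supports.

### Method

The deduction of Theorem B in §8 parallels the argument of Lawless [La]. One constructs the comparison map on affine frames, refines a hypercovering one level at a time until the comparison is known on every level, and concludes by cohomological descent. Lawless uses étale hypercoverings of a smooth scheme by standard smooth affines. We use $h$-hypercoverings of a singular scheme by smooth affines. For these, descent on the de Rham–Witt side is the main difficulty.

We first prove descent for *derived* Witt differentials. For blow-ups (§4) we combine Serre vanishing with Frobenius, as [BBE] do in degree zero. In higher degrees this requires a filtration by weights and the Nygaard filtration. For finite covers (§5) we construct a trace in a universal case. Alterations then show that rational derived Witt differentials of an affine scheme are concentrated in degree zero (§6).

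Descent gives Theorem C. The integral Theorem A follows because $p^c$ embeds $\mathcal W_r\Omega^i_A$ in the image of the finitely generated module $W_{r+c}\Omega^i_A$ for suitable $c$.

## 2. Preliminaries

Complexes are graded cohomologically, and a simplicial abelian group is regarded as a complex in degrees $\le0$. Presheaves of complexes take values in derived $\infty$-categories. Polynomial algebras may have infinitely many variables.

A *Dieudonné complex* is a complex $M$ of abelian groups with a graded endomorphism $F$ satisfying $dF=pFd$. It is *saturated* if it is $p$-torsion-free and $F$ is a bijection from $M$ onto $d^{-1}(pM)$. There is then an injective operator $V$ with
$$FV=VF=p,\qquad FdV=d,\qquad Vd=p\,dV.$$
Put $\mathcal W_rM=M/(V^rM+dV^rM)$. A saturated complex is *strict* if $M=\varprojlim\mathcal W_rM$.

We use the following facts. Those about saturated complexes are in [BLM, §§2–5], and those about the classical complex are in [Il1] and [LZ].

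**(S1)** The inclusion of strict complexes into Dieudonné complexes has an additive left adjoint $\mathcal W\mathrm{Sat}$. The same construction gives the left adjoint for Dieudonné algebras. In particular, the kernel of a map of strict complexes is strict. Strict complexes are termwise $p$-adically complete.

**(S2)** For saturated $M$, the operator $F$ induces isomorphisms $\mathcal W_1M^j\cong H^j(M/p)$, and $M/p\to\mathcal W_1M$ is a quasi-isomorphism.

**(S3)** The functor $A\mapsto\mathcal W\Omega_A$, from $\mathbf F_p$-algebras to strict Dieudonné algebras, is left adjoint to $B\mapsto B^0/VB^0$. If $\tilde A$ is a $p$-torsion-free lift of $A$ with a Frobenius lift, then $\mathcal W\Omega_A=\mathcal W\mathrm{Sat}(\widehat\Omega_{\tilde A})$, naturally in these data. Here $\widehat\Omega$ is the $p$-completed de Rham complex. If moreover $A$ is smooth over $k$, then $\widehat\Omega_{\tilde A}\to\mathcal W\Omega_A$ is a quasi-isomorphism.

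**(S4)** There are natural $W_r(A)$-linear maps $W_r\Omega_A\to\mathcal W_r\Omega_A$. They are isomorphisms for smooth $k$-algebras. Both sides commute with filtered colimits, so they are also isomorphisms for all polynomial $k$-algebras. In these cases $W\Omega_A$ is strict and $\mathcal W_1(W\Omega_A)=\Omega_{A/k}$.

**(S5)** For $X\in\mathrm{Sch}$, the scheme $W_rX$ is Noetherian, $W_r\Omega^i_X$ is coherent, and $\mathcal W_r\Omega^i_X$ is quasi-coherent. The transition maps in $r$ are surjective. Hence $W\Omega^i_X$ and $\mathcal W\Omega^i_X$ have no higher cohomology on affine opens.

**Lemma 2.1.** *If $P\to A$ is a surjection of $k$-algebras, then $W\Omega^i_P\to W\Omega^i_A$ is surjective.*

*Proof.* By the universal property of the classical complex, $W_r\Omega_A$ is the quotient of $W_r\Omega_P$ by the differential graded ideal generated by $\ker(W_r(P)\to W_r(A))$. Indeed, these ideals are stable under $V$, because $V(x_0\,dx_1\cdots dx_i)=Vx_0\,dVx_1\cdots dVx_i$. Their transition maps are surjective, so surjectivity passes to the limit. ∎

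**Lemma 2.2.** *For saturated $M$, multiplication by $p$ induces an injection $\mathcal W_rM\to\mathcal W_{r+1}M$.*

*Proof.* The map is well defined because $pV^r=V^{r+1}F$. Suppose $px=V^{r+1}a+dV^{r+1}b$. Applying $F^{r+1}d$ gives $da\in pM$, so $a=Fa'$. Then $dV^{r+1}b=p(x-V^ra')$. Applying $F^{r+1}$ gives $db\in pM$, so $b=Fb'$. Dividing by $p$, we get $x=V^ra'+dV^rb'$. ∎

**Lemma 2.3.** *Let $C\to C'$ be a map of complexes of $\mathbf Z[z]$-modules whose terms are $z$-torsion-free and $z$-adically complete. If it is a quasi-isomorphism modulo $z$, it is a quasi-isomorphism.*

*Proof.* By induction it is a quasi-isomorphism modulo every $z^n$. Now take the inverse limit, in which all transition maps are surjective. ∎

## 3. Derived Witt differentials

Fix $i\ge0$. For a strict complex $M$ in nonnegative degrees, put
$$M^{\le i}=(M^0\to\cdots\to M^i).$$
In degree $j$ define
$$v=p^{i-j}V,\qquad \varphi=p^jF.$$
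These are endomorphisms of the complex $M^{\le i}$, and
$$v\varphi=\varphi v=p^{i+1}.\tag{3.1}$$

The map $v$ is injective, and each term of $M^{\le i}$ is $v$-adically complete. Indeed, $v^nM^j\subset V^nM^j$, so $\bigcap v^nM^j=0$. Also every series $\sum v^nx_n$ converges in $\varprojlim\mathcal W_rM^j$, on which $v$ is continuous.

We say that a functor with values in bounded complexes is *built from* certain functors if it is obtained from them by finitely many natural extensions and natural quasi-isomorphisms.

**Lemma 3.1.** *The functor $M\mapsto M^{\le i}/v$ is built from the functors $\mathcal W_1M^j[-j]$, $0\le j\le i$.*

*Proof.* We use the Nygaard filtration (cf. [BLM, §8]). It consists of the subcomplexes
$$\mathcal N^aM^j=\begin{cases}p^{a-j-1}VM^j,&j<a,\\ M^j,&j\ge a.\end{cases}$$
We have $\mathcal N^0M=M$ and $M/\mathcal N^{i+1}M=M^{\le i}/v$.

Consider the chain map $\mathcal N^aM/\mathcal N^{a+1}M\to M/p$ given by $p^{j-a}F$ in degree $j$. For $j<a$ it sends $p^{a-j-1}Vx$ to $x$, so it is bijective. For $j=a$ it identifies $M^a/VM^a$ with $FM^a/pM^a$, the group of cocycles. For $j>a$ its source is zero. So it is an isomorphism onto $\tau^{\le a}(M/p)$.

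By (S2), the cohomology of $\mathcal N^aM/\mathcal N^{a+1}M$ is therefore given by the isomorphisms
$$\mathcal W_1M^j\xrightarrow{\ \sim\ }H^j(\mathcal N^aM/\mathcal N^{a+1}M),\qquad y\mapsto p^{a-j}y\qquad(0\le j\le a).\tag{3.2}$$
Filtering each graded piece by its canonical truncations proves the lemma. ∎

Let $LW_r\Omega^i$ be the nonabelian left derived functor of $W_r\Omega^i$ on $k$-algebras, and put
$$LW\Omega^i_A=R\varprojlim_r LW_r\Omega^i_A.$$
Let $P_\bullet\to A$ be any simplicial resolution whose terms are polynomial $k$-algebras. Since $W_r\Omega^i$ commutes with filtered colimits, $W_r\Omega^i_{P_\bullet}$ computes $LW_r\Omega^i_A$. The transition maps in $r$ are surjective, so
$$LW\Omega^i_A\simeq W\Omega^i_{P_\bullet},\tag{3.3}$$
naturally in the resolution. In particular $LW\Omega^i_A\in D^{\le0}(W)$.

We pass between $W\Omega^i$ and the complexes $W\Omega^{\le i}$ by the exact sequence
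$$0\to W\Omega^i[-i]\to W\Omega^{\le i}\to W\Omega^{\le i-1}\to0.\tag{3.4}$$

**Lemma 3.2.** *If $A$ is smooth, then $LW\Omega^i_A\simeq W\Omega^i_A$. On affine schemes, $LW\Omega^i$ satisfies descent for finite affine open coverings.*

*Proof.* Use functorial polynomial resolutions and finite alternating Čech complexes. Both assertions then say that an explicit map of total complexes is a quasi-isomorphism. By (3.4) it suffices to treat the complexes $W\Omega^{\le i}$. By Lemma 2.3 we may reduce modulo $v$. Lemma 3.1 then reduces us to the same assertions for the derived exterior powers $L\Omega^j_{A/k}$ of the cotangent complex. These equal $\Omega^j_{A/k}$ for smooth $A$, and they are quasi-coherent in $A$. ∎

Inverting $p$ commutes with finite Čech complexes. So $\operatorname{Spec}A\mapsto LW\Omega^i_A[1/p]$ extends uniquely to a Zariski sheaf
$$\mathcal E^i:\mathrm{Sch}^{\rm op}\to D(K).$$
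For smooth $X$ we have $\mathcal E^i(X)=R\Gamma(X,W\Omega^i_X)[1/p]$.

## 4. Descent for blow-ups

An *abstract blow-up* of $X$ consists of a closed subscheme $Z\subset X$ and a proper map $X'\to X$ that is an isomorphism over $X\setminus Z$. We write $Z'=Z\times_XX'$.

**Theorem 4.1.** *For every abstract blow-up in $\mathrm{Sch}$,*
$$\mathcal E^i(X)\xrightarrow{\ \sim\ }\mathcal E^i(X')\times_{\mathcal E^i(Z')}\mathcal E^i(Z).$$

### 4.1. Weights

A *filtered algebra* is a $k$-algebra $B$ with a decreasing multiplicative filtration by ideals $\mathrm{Fil}^nB$, where $\mathrm{Fil}^nB=B$ for $n\le0$. A *weighted polynomial algebra* is a polynomial algebra $P$ whose variables have degrees in $\mathbf Z_{\ge0}$. It is filtered by letting $\mathrm{Fil}^nP$ be the span of the monomials of degree $\ge n$. Morphisms are required to preserve the filtration, but not the grading.

For such a $P$, the algebra $W_r\Omega_P$ is graded by *weights* in $\mathbf Z[1/p]_{\ge0}$. This follows from the explicit description of the de Rham–Witt complex of a polynomial ring ([Il1, I.2], [LZ, §2]). If $b$ is a scalar multiple of a monomial, then $[b]$ has weight $\deg b$. Restriction and $d$ preserve weights, $F$ multiplies them by $p$, and $V$ divides them by $p$.

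For a set $U$ of weights, let $\pi_U$ be the projector onto the weights in $U$. It acts on each $W_r\Omega_P$, and hence on $W\Omega_P$. It commutes with $d$, and
$$\pi_UV=V\pi_{pU},\qquad F\pi_U=\pi_{pU}F.\tag{4.1}$$
Write $G^w$ for the image of $\pi_{[w,\infty)}$ and $G^+$ for the image of $\pi_{(0,\infty)}$. The weight zero part comes from the variables of degree zero, so
$$0\to G^+W\Omega_P\to W\Omega_P\to W\Omega_{P/\mathrm{Fil}^1P}\to0\tag{4.2}$$
is exact. In particular $G^+W\Omega_P$ is functorial in $P$.

**Lemma 4.2.** *The subcomplexes $G^wW_r\Omega_P$ and $G^wW\Omega_P$ are functorial for filtered maps.*

*Proof.* Consider the Witt vectors $(b_0,\dots,b_{r-1})$ with $b_n\in\mathrm{Fil}^{\lceil p^nw\rceil}P$ for all $n$. They form a subgroup, because the Witt addition polynomials are isobaric. By induction along the $V$-filtration, this subgroup is generated by the elements $V^n[b]$, with $b$ a scalar multiple of a monomial of degree $\ge p^nw$. So it equals $G^wW_r(P)$, which is therefore functorial.

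The complex $W_r\Omega_P$ is a quotient of $\Omega_{W_r(P)}$. Hence $G^wW_r\Omega^j_P$ is spanned by the forms $\xi_0\,d\xi_1\cdots d\xi_j$ with $\xi_l\in G^{w_l}W_r(P)$ and $\sum w_l\ge w$. This proves functoriality for each $r$, and we pass to the limit. ∎

For the rest of §4 write $T(P)=W\Omega_P^{\le i}$. By (4.1), the projectors preserve the Nygaard filtration. They also commute with the isomorphisms (3.2). Taking direct summands in the proof of Lemma 3.1 gives two facts.

**(W1)** The functor $G^wT/vG^{pw}T=\pi_{[w,\infty)}(T/v)$ is built from the functors $G^w\Omega^j[-j]$, $0\le j\le i$.

**(W2)** For each $P$, the complex $\pi_{(0,1)}(T(P)/v)$ is acyclic, since $\Omega^j_P$ has only integral weights.

The functor sending a filtered algebra $B$ to the family of sets $(\mathrm{Fil}^nB)_{n\ge0}$ has a left adjoint, whose values are weighted polynomial algebras. Let $P_\bullet(B)\to B$ be the associated bar resolution. For each $n$, the augmented simplicial set $\mathrm{Fil}^nP_\bullet(B)\to\mathrm{Fil}^nB$ has an extra degeneracy, so it is a resolution. Thus $P_\bullet(B)$ is a polynomial resolution of $B$, and $P_\bullet(B)/\mathrm{Fil}^1$ is a polynomial resolution of $B/\mathrm{Fil}^1B$.

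### 4.2. The defect of descent

Let $A$ be a finitely generated $k$-algebra and $I=(a_1,\dots,a_m)$ an ideal. In the Rees algebra $A[It]$ put $u_l=a_lt$ and $u_J=\prod_{l\in J}u_l$. For nonempty $J\subset\{1,\dots,m\}$, let $A_J$ be the ring of the chart $D_+(u_J)$ of the blow-up $\operatorname{Proj}A[It]$. Put $A_\emptyset=A$. Filter each $A_J$ by the ideals $I^nA_J$.

Let $\Phi$ be a functor from weighted polynomial algebras to complexes in a fixed bounded range of degrees. Define
$$\delta(\Phi)=\operatorname{Tot}\Bigl(\Phi(P_\bullet(A))\to\bigoplus_{|J|=1}\Phi(P_\bullet(A_J))\to\bigoplus_{|J|=2}\Phi(P_\bullet(A_J))\to\cdots\Bigr),$$
with the term indexed by $J$ in Čech degree $|J|$. Each total degree involves finitely many terms. Hence $\delta$ is exact, preserves quasi-isomorphisms, and commutes with products and inverse limits.

By (3.3), (4.2) and Zariski descent, Theorem 4.1 for the blow-up of $I$ is equivalent to the acyclicity of $\delta(G^+W\Omega^i)[1/p]$. We prove this in three steps.

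**Lemma 4.3.** *For all $j$ and $q$, we have $\delta(G^w\Omega^j)\in D^{\le-q}$ for all sufficiently large integers $w$.*

*Proof.* For a filtered algebra $B$, let $R(B)=\bigoplus_{n\in\mathbf Z}\mathrm{Fil}^nB\cdot t^n$. This is a graded algebra over $k[s]$, where $s=t^{-1}$.

For a weighted polynomial algebra $P$, the ring $R(P)$ is polynomial over $k[s]$ on the elements $xt^{\deg x}$, where $x$ runs through the variables. Setting $s=1$ identifies the degree $w$ part of $\Omega^j_{R(P)/k[s]}$ with $G^w\Omega^j_P$. Moreover, $R(P_\bullet(B))\to R(B)$ is a resolution. Writing $R_J=R(A_J)$, we obtain
$$H^b\bigl(G^w\Omega^j_{P_\bullet(A_J)}\bigr)=(N^b_J)_w,\qquad\text{where }N^b_J=H^b\bigl(L\Omega^j_{R_J/k[s]}\bigr).$$
The algebra $R_J$ is of finite type over $k[s]$, so $N^b_J$ is a finitely generated graded $R_J$-module. Its part in degrees $\ge0$ is finitely generated over $(R_J)_{\ge0}$.

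Let $l\in J$. The ideal $IA_J$ is generated by the nonzerodivisor $a_l$. Therefore $(R_J)_{\ge0}=A_J[u_l]$ and
$$R_\emptyset[1/u_J]=A_J[u_l^{\pm1}]=R_J[1/u_J].$$
The cotangent complex commutes with localization, so $N^b_\emptyset[1/u_J]=N^b_J[1/u_J]$. On a finitely generated graded $A_J[u_l]$-module, multiplication by $u_l$ is bijective in large degrees. Thus
$$(N^b_J)_w=N^b_\emptyset[1/u_J]_w\qquad(w\gg0).$$

For fixed $b$ and large $w$, the complex
$$0\to(N^b_\emptyset)_w\to\bigoplus_{|J|=1}(N^b_J)_w\to\bigoplus_{|J|=2}(N^b_J)_w\to\cdots$$
is therefore the augmented Čech complex of the coherent sheaf $\widetilde{N^b_\emptyset}(w)$ on $\operatorname{Proj}A[It]$. By Serre's theorems it is exact for large $w$.

Choose $w$ so large that this holds for the finitely many $b$ with $-q-m<b\le0$. The remaining rows of the Čech spectral sequence contribute only in total degrees $\le-q$. ∎

**Lemma 4.4.** *For every $q$ there is an $e$ such that $p^e$ kills $H^b\delta(G^1T)$ and $H^b\delta(G^pT)$ for all $b>-q$.*

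*Proof.* By Lemma 4.3, choose $w_0$ such that $\delta(G^w\Omega^j[-j])\in D^{\le-q-1}$ for all $j\le i$ and all integers $w\ge w_0$.

Fix such a $w$. Since $T$ is $v$-adically complete, (4.1) gives
$$G^wT=\varprojlim_n\,G^wT/v^nG^{p^nw}T.$$
The successive quotients of this filtration are isomorphic to $G^{p^nw}T/vG^{p^{n+1}w}T$. By (W1), $\delta$ sends each of them into $D^{\le-q-1}$, because $p^nw\ge w_0$. The Milnor exact sequence now gives
$$\delta(G^wT)\in D^{\le-q}\qquad(w\ge w_0).$$

Choose $c$ with $p^c\ge w_0$. For $w\in\{1,p\}$, the composite
$$G^wT\xrightarrow{\ \varphi^c\ }G^{p^cw}T\xrightarrow{\ v^c\ }G^wT$$
is multiplication by $p^{c(i+1)}$, by (3.1). So we may take $e=c(i+1)$. ∎

No fixed power of Frobenius moves all positive weights above $w_0$, since they accumulate at $0$. The next lemma deals with this by expressing $G^+T$ in terms of $G^1T$ and $G^pT$.

**Lemma 4.5.** *The map $\sum y_nz^n\mapsto\sum v^ny_n$ induces a natural quasi-isomorphism*
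$$\operatorname{Cone}\bigl(G^pT[[z]]\xrightarrow{\ v-z\ }G^1T[[z]]\bigr)\longrightarrow G^+T.$$

*Proof.* The arrow $v-z$ uses the map $v:G^pT\to G^1T$ and the inclusion $G^pT\subset G^1T$. The complex $G^+T$ is a direct summand of $T$ compatibly with $v$, so it is $v$-adically complete. The summation map is thus defined, and its composite with $v-z$ is zero.

Let $z$ act on $G^+T$ by $v$. The map in the statement is then $\mathbf Z[z]$-linear, and both sides are termwise $z$-torsion-free and $z$-adically complete. Modulo $z$, the source becomes $\operatorname{Cone}(v:G^pT\to G^1T)$. Since $v$ is injective, this is quasi-isomorphic to $G^1T/vG^pT$. So modulo $z$ our map is identified with the inclusion
$$\pi_{[1,\infty)}(T/v)\subset\pi_{(0,\infty)}(T/v).$$
This is a quasi-isomorphism by (W2). Apply Lemma 2.3. ∎

*Proof of Theorem 4.1.* Since $\delta$ commutes with products, Lemma 4.5 gives exact sequences
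$$\prod_{n\ge0}H^b\delta(G^1T)\to H^b\delta(G^+T)\to\prod_{n\ge0}H^{b+1}\delta(G^pT).$$
By Lemma 4.4, $p^{2e}$ kills the middle group for $b>-q$. As $q$ is arbitrary, $\delta(G^+T)[1/p]$ is acyclic. This holds for every $i$, so (3.4) shows that $\delta(G^+W\Omega^i)[1/p]$ is acyclic.

This proves the theorem for the blow-up of any closed subscheme of an affine scheme. By Zariski descent it holds for the blow-up of any closed subscheme of any $X\in\mathrm{Sch}$. The blow-up of a nilpotent ideal is empty, so in particular
$$\mathcal E^i(X)\simeq\mathcal E^i(X_{\rm red}).\tag{4.3}$$

The reduction of the general case is standard. By Raynaud–Gruson [St, Tag 081T], there is a blow-up $X''\to X$, with centre $Z_1$ supported in $Z$, that factors through $X'$. After multiplying the ideal of $Z_1$ by that of $Z$, we may assume that $Z_1$ and $Z$ have the same support.

Then $X''$ is also the blow-up of $X'$ along $Z_1'=Z_1\times_XX'$. Indeed, the universal property of blowing up gives maps in both directions. They are mutually inverse on the open set $X\setminus Z$, which is schematically dense in both blow-ups.

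Write $\mathcal E^i(X,Z)$ for the fibre of $\mathcal E^i(X)\to\mathcal E^i(Z)$. In
$$\mathcal E^i(X,Z_1)\to\mathcal E^i(X',Z'_1)\to\mathcal E^i(X'',Z_1\times_XX''),$$
the second map and the composite are isomorphisms. Hence so is the first. By (4.3) we may replace $Z_1$ by $Z$. ∎

## 5. A trace for monogenic covers

A *monogenic cover* is a map $\operatorname{Spec}A[t]/(f)\to\operatorname{Spec}A$, where $f$ is monic of degree $n\ge1$.

**Proposition 5.1.** *Put $A'=A[t]/(f)$. There are maps $LW\Omega^i_{B\otimes_AA'}\to LW\Omega^i_B$, natural in the $A$-algebra $B$, such that the composite*
$$LW\Omega^i_B\to LW\Omega^i_{B\otimes_AA'}\to LW\Omega^i_B$$
*is multiplication by $n$.*

*Proof.* Let $e_1,\dots,e_n$ be the elementary symmetric polynomials in $x_1,\dots,x_n$, and let $S_{n-1}\subset S_n$ be the stabilizer of $x_1$. Put
$$\Lambda=k[e_1,\dots,e_n]\ \subset\ \Lambda'=k[x_1,\dots,x_n]^{S_{n-1}}\ \subset\ \Lambda''=k[x_1,\dots,x_n].$$
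All three are polynomial $k$-algebras, and $\Lambda'=\Lambda[x_1]=\Lambda[t]/\prod_l(t-x_l)$. The coefficients of $f$ define a map $\Lambda\to A$ with $A'=A\otimes_\Lambda\Lambda'$.

Let $Q=\Lambda[y]$ be a polynomial $\Lambda$-algebra on a set of variables $y$. Put $Q'=Q\otimes_\Lambda\Lambda'$ and $Q''=Q\otimes_\Lambda\Lambda''$. Let $\tilde Q\subset\tilde Q'\subset\tilde Q''$ be the corresponding rings with coefficients in $W$. The Frobenius lift on $\tilde Q''$ that raises each $x_l$ and each $y$ to the $p$-th power commutes with $S_n$. So it restricts to Frobenius lifts on $\tilde Q$ and $\tilde Q'$.

We claim that
$$\bigl(\Omega^j_{\tilde Q''/W}\bigr)^{S_n}=\Omega^j_{\tilde Q/W}.\tag{5.1}$$
After inverting the discriminant $\Delta=\prod_{l<l'}(x_l-x_{l'})^2$, this is étale Galois descent. After inverting $p$, it is Solomon's theorem [So]: in characteristic zero, the polynomial forms invariant under a finite reflection group are the forms on the quotient. Finally, $\Omega^j_{\tilde Q/W}$ is free over $\tilde Q$, and $\tilde Q[1/p]\cap\tilde Q[1/\Delta]=\tilde Q$ because the prime element $p$ does not divide $\Delta$. This proves (5.1).

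Hence $\omega\mapsto\sum_{g\in S_n/S_{n-1}}g\omega$ defines a $W$-linear map $\Omega_{\tilde Q'/W}\to\Omega_{\tilde Q/W}$ commuting with $d$ and $F$. Complete it and apply $\mathcal W\mathrm{Sat}$. By (S3) and (S4) we obtain a map
$$\mathrm{tr}:W\Omega_{Q'}\to W\Omega_Q$$
whose composite with pullback from $W\Omega_Q$ is $n$. Moreover, the image of $\mathrm{tr}(\omega)$ in $W\Omega_{Q''}$ is $\sum_{g\in S_n/S_{n-1}}g\omega$.

The map $W\Omega_Q\to W\Omega_{Q''}$ is injective. Indeed, summing over all of $S_n$ gives in the same way a map back with composite $n!$, and $W\Omega_Q$ is torsion-free. So the formula for the image of $\mathrm{tr}(\omega)$ characterizes $\mathrm{tr}$. It follows that $\mathrm{tr}$ is natural for all maps of polynomial $\Lambda$-algebras, whether or not they lift compatibly with Frobenius.

Now let $Q_\bullet\to B$ be the canonical resolution by polynomial $\Lambda$-algebras. Since $\Lambda'$ is free over $\Lambda$, the simplicial ring $Q'_\bullet$ is a resolution of $B\otimes_AA'$. Its terms are polynomial over $k$. Apply $\mathrm{tr}$ termwise and use (3.3). ∎

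## 6. Descent for the $h$-topology

The $h$-topology on $\mathrm{Sch}$ is generated by Zariski coverings and proper surjections. Let $\mathcal E$ be a Zariski sheaf of complexes. Call $Y\to X$ a *descent morphism* for $\mathcal E$ if $\mathcal E$ sends the augmented Čech nerve of every base change of $Y\to X$ to a limit diagram. We use the following formal facts.

- Morphisms with a section are descent morphisms. Descent morphisms are stable under composition. If a composite $Y'\to Y\to X$ is a descent morphism, so is $Y\to X$ [LiZ, §3.1].
- If all proper surjections are descent morphisms, then $\mathcal E$ is an $h$-sheaf.
- A sheaf with values in $D^{\ge0}$ satisfies descent for hypercoverings, since truncated objects are hypercomplete [Lu, §§6.5.2–6.5.3].

We also use de Jong's theorem [dJ, Theorem 4.1]. Since $k$ is perfect, every integral $X\in\mathrm{Sch}$ admits a proper, surjective, generically étale map $Y\to X$ with $Y$ smooth and integral.

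**Proposition 6.1.** *The functor $\mathcal E^i$ is an $h$-sheaf.*

*Proof.* Suppose that $S\to X$ factors through $Y\to X$. Then $Y\to X$ is a descent morphism for the functor $\mathcal E^i(-\times_XS)$ on $X$-schemes, because it acquires a section over $S$. This property passes to finite limits and retracts of functors. Theorem 4.1 therefore shows that $X'\sqcup Z\to X$ is a descent morphism for $\mathcal E^i$, for every abstract blow-up. Likewise, Proposition 5.1 shows that monogenic covers are descent morphisms, since $n$ is invertible in $K$.

Let $Y\to X$ be a proper surjection. We show by induction on $\dim X$ that some descent morphism to $X$ factors through $Y$. The empty case is trivial. The covering of $X$ by its reduced irreducible components is obtained from abstract blow-ups. Using this and Zariski coverings, we may assume that $X=\operatorname{Spec}A$ is integral.

Choose a closed point of the generic fibre of $Y$. Its residue field $L$ is finite over $\operatorname{Frac}A$. Any $\theta\in L$, after multiplication by a nonzero element of $A$, has monic minimal polynomial $f\in A[t]$. Then $A[t]/(f)$ is a domain with fraction field $(\operatorname{Frac}A)(\theta)$. Repeating this, we obtain a composite of monogenic covers $X_1\to X$, with $X_1$ integral and with function field $L$.

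The map $Y\times_XX_1\to X_1$ has a rational section. Its closure $X'$ is proper and birational over $X_1$. So $X'\to X_1$ is an isomorphism outside a closed subscheme $Z$ with $\dim Z<\dim X$. By induction, $Y\times_XZ\to Z$ is a descent morphism. Hence so is the composite
$$X'\sqcup(Y\times_XZ)\to X'\sqcup Z\to X_1\to X,$$
and it factors through $Y$. ∎

**Proposition 6.2.** *We have $\mathcal E^i(X)\in D^{\ge0}(K)$ for every $X\in\mathrm{Sch}$. Consequently $\mathcal E^i$ satisfies descent for $h$-hypercoverings, and $\mathcal E^i(X)$ is concentrated in degree $0$ when $X$ is affine.*

*Proof.* We argue by induction on $\dim X$. The subcategory $D^{\ge0}$ is closed under limits. By Zariski descent and (4.3), we may assume that $X$ is affine and reduced. If $X_1$ is an irreducible component and $X_2$ is the union of the others, Theorem 4.1 gives
$$\mathcal E^i(X)=\mathcal E^i(X_1)\times_{\mathcal E^i(X_1\cap X_2)}\mathcal E^i(X_2),$$
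and $\dim(X_1\cap X_2)<\dim X$. So we may assume that $X=\operatorname{Spec}A$ is integral.

Choose $Y\to X$ as in de Jong's theorem. Write $k(Y)=k(X)(\theta)$, where the monic minimal polynomial $f$ of $\theta$ lies in $A[t]$. Put $X'=\operatorname{Spec}A[t]/(f)$. Since $Y$ is normal, $\theta$ is a regular function on $Y$. It defines a proper birational map $Y\to X'$.

This map is an abstract blow-up whose centre and exceptional locus have dimension $<\dim X$. For $b<0$, Theorem 4.1 and the induction hypothesis give
$$H^b\mathcal E^i(X')\cong H^b\mathcal E^i(Y)=H^b(Y,W\Omega^i_Y)[1/p]=0.$$
By Proposition 5.1, $\mathcal E^i(X)$ is a retract of $\mathcal E^i(X')$. So $\mathcal E^i(X)\in D^{\ge0}$.

The last assertion follows because $LW\Omega^i_A\in D^{\le0}$. ∎

## 7. Proofs of Theorems C, A and D

**Proof of Theorem C.** Let $X=\operatorname{Spec}A$, and let $P_\bullet\to A$ be a polynomial resolution. Put
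$$\Theta=\operatorname{coker}\bigl(\partial_0-\partial_1:W\Omega_{P_1}\to W\Omega_{P_0}\bigr).$$
By (3.3), $\Theta^i=H^0(LW\Omega^i_A)$.

The face maps $\partial_0,\partial_1$ have a common section. So the image of $\partial_0-\partial_1$ is an $F$-stable differential graded ideal, and $\Theta$ is a Dieudonné algebra. The ring $A$ is the coequalizer of $P_1\rightrightarrows P_0$. By (S3) and (S4), maps from $\mathcal W\Omega_A$ to a strict Dieudonné algebra are therefore the same as maps from $\Theta$. Thus
$$\mathcal W\Omega_A=\mathcal W\mathrm{Sat}(\Theta).\tag{7.1}$$

By de Jong's theorem, every object of $\mathrm{Sch}$ has an $h$-covering by a smooth affine scheme. Choose such coverings $Y_0\to X$ and $Y_1\to Y_0\times_XY_0$, and put
$$N=\ker\bigl(W\Omega(Y_0)\rightrightarrows W\Omega(Y_1)\bigr).$$
This complex is strict by (S1), and it vanishes in degrees $>\dim Y_0$. Functoriality gives maps
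$$\Theta\twoheadrightarrow W\Omega_A\to\mathcal W\Omega_A\to N,\tag{7.2}$$
the first of which is surjective by Lemma 2.1.

By Propositions 6.1 and 6.2, the presheaf $H^0\mathcal E^i$ is an $h$-sheaf. Hence
$$\Theta^i[1/p]\xrightarrow{\ \sim\ }N^i[1/p].$$
Derived $p$-complete modules are closed under kernels and cokernels. So the kernel and cokernel of $\Theta^i\to N^i$ are derived $p$-complete and $p$-power torsion. Any such module is killed by a single power of $p$ [Bh].

Let $M\subset N$ be the image of $\Theta$. Since $N$ is a bounded complex, there is a $c$ with $p^cN\subset M$. The complex $M$ is the quotient of $\Theta$ by its torsion, and strict complexes are torsion-free. So (7.1) gives $\mathcal W\mathrm{Sat}(M)=\mathcal W\Omega_A$.

Apply the additive functor $\mathcal W\mathrm{Sat}$ to the maps of Dieudonné complexes
$$M\hookrightarrow N\xrightarrow{\ p^c\ }M.$$
We find that multiplication by $p^c$ on $\mathcal W\Omega_A$ factors through the map $\mathcal W\Omega_A\to N$. As $\mathcal W\Omega_A$ is torsion-free, this map is injective. Therefore
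$$p^cN\subset M\subset\mathcal W\Omega_A\subset N,\tag{7.3}$$
and $M$ is the image of $W\Omega_A$.

So $p^c$ kills the cokernel of $W\Omega^i_A\to\mathcal W\Omega^i_A$. By (7.2), the kernel is a quotient of $\ker(\Theta^i\to N^i)$, which is killed by a power of $p$. ∎

One can choose $Y_0$ with $\dim Y_0=\dim X$, so (7.3) also recovers the vanishing $\mathcal W\Omega^i_X=0$ for $i>\dim X$ of [Fe].

**Proof of Theorem A.** Let $A$ and $c$ be as above. By Lemma 2.2, the $W(A)$-linear map
$$p^c:\mathcal W_r\Omega^i_A\longrightarrow\mathcal W_{r+c}\Omega^i_A$$
is injective. By (7.3), its image lies in the image of $W_{r+c}\Omega^i_A$. The latter is a finitely generated module over the Noetherian ring $W_{r+c}(A)$. Hence $\mathcal W_r\Omega^i_A$ is finitely generated. Together with (S5), this proves coherence.

Now let $X$ be proper. Using a finite affine covering, $R\Gamma(X,\mathcal W\Omega^\bullet_X)$ is represented by a bounded complex of torsion-free, $p$-adically complete $W$-modules. By (S2), its reduction modulo $p$ is $R\Gamma(X,\mathcal W_1\Omega^\bullet_X)$. This has finite-dimensional total cohomology, since the sheaves $\mathcal W_1\Omega^i_X$ are coherent. A derived $p$-complete complex of $W$-modules with perfect reduction modulo $p$ is perfect. ∎

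**Proof of Theorem D.** The proof of Theorem C shows that all maps in (7.2) become isomorphisms after inverting $p$. By Proposition 6.2 and (S5), the natural maps
$$\mathcal E^i(X)\to R\Gamma(X,W\Omega^i_X)[1/p]\to R\Gamma(X,\mathcal W\Omega^i_X)[1/p]\tag{7.4}$$
are therefore isomorphisms for affine $X$. By Zariski descent they are isomorphisms for all $X\in\mathrm{Sch}$. Proposition 6.2 now gives descent for $h$-hypercoverings.

The $h$-sheaf $\mathcal E^i$ takes values in $D^{\ge0}$. By its description on affines, its only cohomology sheaf is $(W\Omega^i\otimes\mathbf Q)_h$, in degree $0$. Hence $\mathcal E^i(X)=R\Gamma_h(X,(W\Omega^i\otimes\mathbf Q)_h)$. Finally, Zariski cohomology on the Noetherian scheme $X$ commutes with $\otimes\,\mathbf Q$. ∎

## 8. Comparison with rigid cohomology

### 8.1. Convergent cohomology

A *frame* $(X,\mathcal P)$ is a closed immersion of $X\in\mathrm{Sch}$ into a smooth separated $p$-adic formal $W$-scheme $\mathcal P$ of finite type. Let $]X[_{\mathcal P}$ be the tube of $X$ in the generic fibre, and put
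$$\mathrm{dR}(X,\mathcal P)=R\Gamma(\,]X[_{\mathcal P},\Omega^\bullet).$$
We use the following results.

**(R1)** An open covering of $\mathcal P$ induces an admissible covering of the tube. If $\mathcal P=\operatorname{Spf}D$, the tube is an increasing union of Weierstrass domains. It is then quasi-Stein, $D[1/p]$ is dense in its ring of functions, and $\mathrm{dR}(X,\mathcal P)$ is the complex of global forms. See [Be2, §1].

**(R2)** If $(X,\mathcal P')\to(X,\mathcal P)$ is the identity on $X$ and $\mathcal P'\to\mathcal P$ is smooth, then $\mathrm{dR}(X,\mathcal P)\simeq\mathrm{dR}(X,\mathcal P')$. This is Berthelot's Poincaré lemma [Be2, §1].

**(R3)** Let $(Y,\mathcal Q)\to(X,\mathcal P)$ be a map of frames, with $Y\to X$ proper and surjective and $\mathcal Q\to\mathcal P$ smooth and proper. Then $\mathrm{dR}$ sends its augmented Čech nerve to a limit diagram. This is Tsuzuki's proper descent theorem [Ts, §2], in the case of empty boundary and constant coefficients.

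Convergent cohomology is obtained by gluing the complexes $\mathrm{dR}(X,\mathcal P)$ in the Zariski topology. It is the rigid cohomology of the pair $(X,X)$. For proper $X$ it is $R\Gamma_{\rm rig}(X/K)$ by definition.

We need a functorial model, which we obtain by using all presentations at once (cf. [Bes]). For $X=\operatorname{Spec}A$, a finite set $S\subset A$ of algebra generators gives a frame $(X,\widehat{\mathbf A}^S)$, with coordinates $x_a$ for $a\in S$. Put
$$C(A)=\varinjlim_S\ \Omega^\bullet(\,]X[_{\widehat{\mathbf A}^S}).$$
This is a differential graded algebra. It is functorial in $A$: a homomorphism $f$ acts by $x_a\mapsto x_{f(a)}$.

For an affine frame $(X,\mathcal P)$, (R1) and (R2) give quasi-isomorphisms
$$\Omega^\bullet(\,]X[_{\mathcal P})\longrightarrow\varinjlim_S\ \Omega^\bullet(\,]X[_{\mathcal P\times\widehat{\mathbf A}^S})\longleftarrow C(A),$$
natural in the frame. Hence $C$ satisfies Zariski descent, and its extension to $\mathrm{Sch}$ is $R\Gamma_{\rm conv}(-/K)$. Gluing over affine opens identifies $R\Gamma_{\rm conv}(X/K)$ with $\mathrm{dR}(X,\mathcal P)$, naturally in arbitrary frames.

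**Lemma 8.1.** *Both $R\Gamma_{\rm conv}(-/K)$ and $R\Gamma(-,\mathcal W\Omega^\bullet)[1/p]$ satisfy descent for $h$-hypercoverings.*

*Proof.* Let $(X,\mathcal P)$ be an affine frame, and let $Y\subset\mathbf P^n_X$ be a closed subscheme surjecting onto $X$. Apply (R3) to $(Y,\widehat{\mathbf P}^n\times\mathcal P)\to(X,\mathcal P)$. The same applies after any affine base change, so $Y\to X$ is a descent morphism for $R\Gamma_{\rm conv}$. By Chow's lemma and Zariski descent, so is every proper surjection. Thus $R\Gamma_{\rm conv}$ is an $h$-sheaf with values in $D^{\ge0}$.

For the second functor, each $R\Gamma(-,\mathcal W\Omega^{\le i})[1/p]$ satisfies descent by (7.4) and Proposition 6.2. The functor $R\Gamma(-,\mathcal W\Omega^{>i})[1/p]$ takes values in $D^{>i}$. So descent holds for the full complex in any given range of degrees, as we see by taking $i$ large. ∎

### 8.2. The comparison map

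The construction follows those of [BBE] and [DLZ]. A *Witt frame* for $X=\operatorname{Spec}A$ is an affine frame $(X,\operatorname{Spf}D)$ together with a $W$-algebra map $\kappa:D\to W(A)$ lifting $D\to A$.

Put $B=\mathcal W\Omega^0_A$. This is a torsion-free, $p$-adically complete $W(A)$-algebra. Write $\ker(D\to A)=(p,g_1,\dots,g_m)$. Each $\kappa(g_l)$ lies in $VW(A)$, and $(Vx)^2=pV(x^2)$. So $t_l\mapsto\kappa(g_l)^2/p$ defines a continuous homomorphism
$$D\langle t_1,\dots,t_m\rangle[1/p]\big/(g_l^2-pt_l)_l\longrightarrow B[1/p].$$
Its source is the ring of the affinoid $\{|g_l|\le|p|^{1/2}\text{ for all }l\}$, which lies in the tube. By restriction we get a continuous map $\mathcal O(\,]X[\,)\to B[1/p]$. By density, it is the unique continuous extension of $\kappa$.

The map $\kappa$ also induces a map of differential graded algebras $\widehat\Omega_{D/W}\to\mathcal W\Omega_A$. Since $\Omega^j(\,]X[\,)=\mathcal O(\,]X[\,)\otimes_D\widehat\Omega^j_{D/W}$, we obtain a multiplicative map
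$$\gamma_\kappa:\Omega^\bullet(\,]X[_{\operatorname{Spf}D})\longrightarrow\mathcal W\Omega^\bullet_A[1/p].$$
By continuity and density, it commutes with $d$ and is natural in the Witt frame.

Make $\widehat{\mathbf A}^S$ a Witt frame by $\kappa(x_a)=[a]$. Passing to the colimit over $S$ gives a natural map of differential graded algebras
$$\gamma_A:C(A)\to\mathcal W\Omega^\bullet_A[1/p].$$
It is compatible with the absolute Frobenius of $A$. This acts on the source semilinearly by $x_a\mapsto x_{a^p}$, and on $\mathcal W\Omega^i_A$ by $p^iF$. By Zariski descent we obtain, for all $X\in\mathrm{Sch}$, a natural map
$$\gamma_X:R\Gamma_{\rm conv}(X/K)\to R\Gamma(X,\mathcal W\Omega^\bullet_X)[1/p],$$
compatible with products and Frobenius.

**Lemma 8.2.** *If $A$ is smooth, then $\gamma_A$ is a quasi-isomorphism.*

*Proof.* Choose a $p$-adically complete smooth lift $\tilde A$ over $W$, with a Frobenius lift compatible with that of $W$. By (S3), $\widehat\Omega_{\tilde A}\to\mathcal W\Omega_A$ is a quasi-isomorphism. Its degree zero component $\kappa:\tilde A\to W(A)$ defines a Witt frame. The tube of this frame is the whole generic fibre, so $\gamma_\kappa$ is a quasi-isomorphism.

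For each $S$ we have maps of Witt frames given by
$$\tilde A\longrightarrow\tilde A\langle x_a:a\in S\rangle\longleftarrow W\langle x_a:a\in S\rangle.$$
Both are smooth. By (R2) and naturality, the comparison map for $\widehat{\mathbf A}^S$ is a quasi-isomorphism. Now pass to the colimit over $S$. ∎

### 8.3. Proof of Theorem B

We construct a split $h$-hypercovering $Y_\bullet\to X$ one level at a time, as in [De, §6.2] and [La, §3]. Given $Y_{\le n-1}$, choose an $h$-covering
$$NY_n\longrightarrow\bigl(\operatorname{cosk}^X_{n-1}Y_{\le n-1}\bigr)_n$$
with $NY_n$ smooth and affine. For $n=0$ the target is $X$. Put
$$Y_n=\coprod_{[n]\twoheadrightarrow[m]}NY_m.$$
Every $Y_n$ is smooth and affine, so every $\gamma_{Y_n}$ is an isomorphism by Lemma 8.2. By Lemma 8.1, $\gamma_X$ is the limit of the maps $\gamma_{Y_n}$. Hence $\gamma_X$ is an isomorphism.

Now let $X$ be proper. The same construction, using only alterations, gives an $h$-hypercovering whose terms $Y_a$ are smooth and proper. By Theorem D and (7.4), there is a Frobenius-equivariant first quadrant spectral sequence
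$$E_1^{ab}=H^b(Y_a,W\Omega^i_{Y_a})[1/p]\ \Longrightarrow\ H^{a+b}(X,\mathcal W\Omega^i_X)[1/p].$$
By [Il1, II.2–3], each $E_1^{ab}$ with the operator $p^iF$ is a finite-dimensional isocrystal with slopes in $[i,i+1)$. The same is therefore true of $H^j(X,\mathcal W\Omega^i_X)[1/p]$.

Finally, consider the Frobenius-equivariant spectral sequence
$$E_1^{ij}=H^j(X,\mathcal W\Omega^i_X)[1/p]\ \Longrightarrow\ H^{i+j}_{\rm rig}(X/K).$$
Different columns have disjoint sets of slopes. So all differentials vanish, and $E_1^{ij}$ is the part of the abutment with slopes in $[i,i+1)$. ∎

**Corollary 8.3.** *Let $X$ be proper over $k$, let $Z\subset X$ be a closed subscheme, and put $U=X\setminus Z$. Let $W\Omega^i_{X,Z}$ be the kernel of $W\Omega^i_X\to W\Omega^i_Z$. Then*
$$H^n_{\mathrm{rig},c}(U/K)^{[i,i+1)}\cong H^{n-i}(X,W\Omega^i_{X,Z})[1/p].$$

*Proof.* The complex $R\Gamma_{\mathrm{rig},c}(U/K)$ is the fibre of $R\Gamma_{\rm rig}(X/K)\to R\Gamma_{\rm rig}(Z/K)$ [Be1, §3]. By Lemma 2.1, $W\Omega^i_X\to W\Omega^i_Z$ is surjective. So Theorems B and C identify this fibre with $R\Gamma(X,W\Omega^\bullet_{X,Z})[1/p]$.

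The long exact sequence for the pair $(X,Z)$ shows that $H^j(X,W\Omega^i_{X,Z})[1/p]$ is finite-dimensional, with slopes in $[i,i+1)$. We conclude as in the proof of Theorem B. ∎

The case $i=0$ of Corollary 8.3 is the main theorem of [BBE].
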